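\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\scal}[1]{\langle #1\rangle}

\title{The three-dimensional XY model has a non-classical correlation length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the correlation length of the three-dimensional XY model does not obey the mean-field law, and that the same holds for the two-component lattice $\Phi^4_3$ model at every positive coupling. At distance $t$ from the critical point, the correlation length exceeds $t^{-1/2}$ by a power of $|\log t|$, for all $t$ outside a set of logarithmic density zero. The proof combines a sum rule for Symanzik's loops with a convexity property behind Ginibre's inequality.
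\end{abstract}

\section{Introduction}

A basic question about a Euclidean field theory is whether it differs from a free field. For the $\Phi^4_3$ measure at a fixed length scale, Hairer and Steele \cite{HS} gave a short answer: its tails are too light to be Gaussian. The question becomes harder at the critical point and at large distances, where the effective coupling is no longer small. There one expects the Wilson--Fisher fixed point, but soft arguments do not prevent the theory from returning to the Gaussian one.

In high dimensions it does return there. This was proved by Aizenman \cite{Aiz} and Fr\"ohlich \cite{Fro} for $d>4$, and for one-component fields by Aizenman and Duminil-Copin \cite{ADC} for $d=4$. In three dimensions the Ising model has very recently been shown to behave differently. Huang's one-bubble inequality \cite{Hua} leads to non-Gaussian scaling limits, and we refer to Li, Mei and Xia \cite{LMX} for the resulting scaling relations and for references to several related preprints. These works use tools specific to one-component spins, such as the switching lemma. For continuous spins, Qiu \cite{Qiu} proved that scaling limits are rotation invariant. As far as we know, however, no result excludes that the three-dimensional XY model has exactly the correlation length of a free field. This model describes the superfluid transition of helium, and its correlation length exponent is numerically $\nu\approx0.672$ \cite{Has}, against the free value $\frac12$.

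Our goal is to exclude this possibility. We consider fields $\ph\colon\Z^3\to\mathbb C$ and write $\ph_x\cdot\ph_y=\operatorname{Re}\ph_x\bar\ph_y$. On a finite set $\Lambda\subset\Z^3$, the \emph{quartic model} with coupling $g>0$ is the probability measure proportional to
\begin{equation}\label{e:quartic}
\exp\Big(2\sum_{\{x,y\}}\ph_x\cdot\ph_y-\sum_x\Big((a_c+t)|\ph_x|^2+\frac g2|\ph_x|^4\Big)\Big)\prod_xd^2\ph_x\;,
\end{equation}
where the first sum runs over the nearest-neighbour edges of $\Lambda$. This is the usual discretisation of the two-component $\Phi^4_3$ measure. The \emph{XY model} has $\ph_x=e^{i\theta_x}$ and is proportional to
\begin{equation}\label{e:XY}
\exp\Big(\beta\sum_{\{x,y\}}\ph_x\cdot\ph_y\Big)\prod_xd\theta_x\;,\qquad\beta=\beta_ce^{-2t}\;.
\end{equation}
In both cases $\scal\cdot$ denotes the limit $\Lambda\uparrow\Z^3$, and
\[
G(x,y)=\scal{\ph_x\bar\ph_y}\;,\qquad\chi(t)=\sum_xG(0,x)\;.
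\]
The critical values $a_c$ and $\beta_c$ are defined by $\inf\{t:\chi(t)<\infty\}=0$, and are finite by \cite{FSS}. For $t>0$ the mass gap, or inverse correlation length, is
\[
m(t)=-\lim_{n\to\infty}\frac1n\log\sum_{x\,:\,x_1=n}G(0,x)\;.
\]
For a free field $m(t)^2$ is comparable to $t$. The bound $m(t)^2\le Ct$ for interacting fields goes back to Glimm and Jaffe \cite{GJ}. We show that it fails to be sharp at almost every scale.

\begin{theorem}\label{t:mass}
Consider the XY model, or the quartic model with any $g>0$. There is a constant $C$ such that, for all $\delta\in(0,1)$ and $\eps\in(0,\frac12)$,
\[
\int_\eps^1\mathbf 1\{m(t)^2\ge\delta t\}\,\frac{dt}t\le C\delta^{-40}\sqrt{|\log\eps|}\;.
\]
In particular,
\[
m(t)\le t^{1/2}\,|\log t|^{-1/200}
\]
for all $t\in(0,\frac13)$ outside a set of logarithmic density zero.
\end{theorem}

A set has logarithmic density zero if its intersection with $[\eps,1]$ has $dt/t$-measure $o(|\log\eps|)$. The second claim follows from the first by taking $\delta=|\log\eps|^{-1/100}$. As a consequence, if $m(t)$ is comparable to a power $t^\nu$, then $\nu>\frac12$. We have not tried to optimise the numerical exponents.

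The same argument applies at the critical point itself. Define the energy by
\[
E_x=|\ph_x|^2\quad\text{(quartic model)}\;,\qquad E_x=\beta\sum_{y\sim x}\ph_x\cdot\ph_y\quad\text{(XY model)}\;.
\]
Let $S_r=\sum_{|x|\le r}\operatorname{Cov}(E_0,E_x)$ be the specific heat at scale $r$. For the massless free field $S_r$ is comparable to $r$, and for our models the infrared bound gives $S_r\le Cr$.

\begin{theorem}\label{t:energy}
For the same models there is a constant $C$ such that, for all $t\in[0,1]$, $\delta\in(0,1)$ and $n\ge1$,
\[
\#\{0\le k\le n:S_{2^k}\ge\delta2^k\}\le C\delta^{-4}\sqrt n\;.
\]
\end{theorem}

Thus the centred critical energy field, normalised as in the free theory, tends to zero along a set of dyadic scales of density one. In particular it does not converge to a non-zero multiple of the Wick square of a free field.

The idea of the proof is as follows. In the random walk representation \cite{BFS}, the observable $|\ph_0|^2$ becomes a random loop through the origin, which acts on the rest of the system as a repulsive defect. Ginibre's inequality bounds the \emph{average} amount by which this defect reduces correlations. If the model scaled like a free field, the loop would reach distance $r$ with probability of order $1/r$, and would then have length $r^2$. A potential of strength about $1/r$ along such a loop is weak enough to act linearly. Every dyadic scale would therefore contribute about equally to the average, which would diverge.

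The device of weakening a defect until it acts linearly is the dilution trick of Aizenman and Fern\'andez \cite{AF}, and our sum rule is related to the one behind the Aizenman--Graham inequality \cite{AG}. Both of those works use random currents to control the non-linear terms. The new ingredient here replaces that control. We observe that the response to a potential, multiplied by the square of the partition function, is log-convex. A \emph{lower} bound on the response in a repulsive potential then follows from an \emph{upper} bound in the opposite, attractive one.

\begin{remark}
Our results fall short of the expected picture in several ways. The gain is logarithmic where a power is expected, and there is an exceptional set of scales. We do not prove that the scaling limit of $\ph$ itself is non-Gaussian. The use of Ginibre's inequality also leaves out spins with three or more components.
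\end{remark}

\begin{remark}
The constants depend on $g$, so the theorems concern the lattice model and do not pass to the continuum $\Phi^4_3$ measure. The obstruction is the logarithmic divergence of $\sum_x(1+|x|)^{-3}$, familiar from the mass renormalisation of $\Phi^4_3$. The same sum produces the square roots in both theorems.
\end{remark}

\subsubsection*{Notation and Conventions}

On $\Z^3$ we write $|x|$ for the supremum norm, $\Lambda_r=\{x:|x|\le r\}$ and $\Gamma(x)=(1+|x|)^{-1}$. Covariances are denoted by $\scal{\,\cdot\,;\cdot\,}$. The constants $c,C$ and those implicit in $\lesssim$ depend only on the model, and not on $t\in[0,1]$ or on $\Lambda$. For the XY model we set $g=\frac12$, which lets us treat the two models together.

\subsection{Article Structure}

In Section~\ref{s:proof} we state three intermediate results and deduce both theorems from them. Section~\ref{s:ineq} recalls the classical inequalities that we use, and proves the convexity property and the sum rule. Section~\ref{s:defect} contains the main estimate. Section~\ref{s:mass} converts a lower bound on the mass gap into a lower bound on the response.

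\section{Proof of Theorems~\ref{t:mass} and~\ref{t:energy}}\label{s:proof}

We work with two quantities,
\[
D_w(z,z')=\scal{\ph_z\cdot\ph_{z'};E_w}\;,\qquad H(x)=\tfrac12\scal{\ph_0^2\,\bar\ph_x^2}\;.
\]
The first is the response of $G(z,z')$ to a local decrease of $t$ at $w$. The second is the mean time spent at $x$ by the loop through the origin. By Ginibre's inequalities both are non-negative, and $H$ increases as $t$ decreases.

A \emph{kernel} is a non-zero, finitely supported function $A\colon\Z^3\times\Z^3\to[0,\infty)$. We write $G(A)=\sum A(z,z')G(z,z')$, and similarly for $D_w(A)$. We also set
\[
\|A\|=\sup_w\sum_{z,z'}A(z,z')\,\Gamma(z-w)\,\Gamma(z'-w)\;.
\]
For the massless free field, $\sup_wD_w(A)$ is comparable to $\|A\|$ and $\sum_{\Lambda_r}H$ is comparable to $r$. Our main estimate says that an interacting model cannot imitate both features.

\begin{theorem}\label{t:key}
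Let $t\in[0,1]$, $n\ge1$ and $\alpha,\gamma\in(0,1]$. Suppose that some kernel $A$ satisfies $D_w(A)\ge\alpha\|A\|$ for all $w\in\Lambda_{2^n}$. Then
\[
\#\Big\{0\le k\le n:\sum_{x\in\Lambda_{2^k}}H(x)\ge\gamma2^k\Big\}\lesssim\alpha^{-2}\gamma^{-2}\sqrt n\;.
\]
\end{theorem}

This is proved in Section~\ref{s:defect}. The next lemma, proved in Section~\ref{s:ineq}, shows that a large response forces $H$ to be large.

\begin{lemma}\label{l:DtoH}
Let $t\in[0,1]$ and let $r\ge1$ be an integer. Then $S_r\lesssim\sum_{\Lambda_{4r}}H$. Moreover,
\[
\sum_{z,z'\in\Lambda_r}D_0(z,z')\ge\zeta r^4\quad\Longrightarrow\quad\sum_{x\in\Lambda_{4r}}H(x)\gtrsim\zeta^2r
\]
for every $\zeta>0$.
\end{lemma}

The last ingredient is proved in Section~\ref{s:mass}.

\begin{lemma}\label{l:mass}
For $t\in(0,1]$ one has $(m(t)\wedge1)^2\lesssim t$. Suppose in addition that $m_0=m(t)\le1$ and $m_0^2\ge\delta t$, where $\delta\in(0,1)$. Then there is $s\in(0,t]$ with $m(s)\in[m_0/4,m_0]$ such that, in the model with parameter $s$,
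\[
\sum_{z,z'\in\Lambda_r}D_0(z,z')\gtrsim\delta^5m_0^{-4}\qquad\text{for all }r\ge C_0\,m_0^{-1}\log(2/\delta)\;.
\]
Here $C_0\ge1$ depends only on the model.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:energy}]
Let $I$ be the set being counted, which we may assume non-empty, and let $R=2^{\max I}$. Choose the kernel $A$ so that $\sum A(z,z')\,\ph_z\cdot\ph_{z'}=\sum_{z\in\Lambda_{5R}}E_z$. Then $\|A\|\lesssim R$. By positivity and translation invariance, $D_w(A)\ge S_R\ge\delta R$ for all $w\in\Lambda_{4R}$. Lemma~\ref{l:DtoH} gives $\sum_{\Lambda_{2^{k+2}}}H\gtrsim\delta2^k$ for every $k\in I$. We conclude by Theorem~\ref{t:key}, with $\max I+2$ in place of $n$ and with $\alpha,\gamma$ of order $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mass}]
By the first claim of Lemma~\ref{l:mass}, the values of $t$ with $m(t)>1$ contribute a bounded amount to the integral. For $i\ge0$ let
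\[
T_i=\{t\in[\eps,1]:m(t)^2\ge\delta t,\ 2^{-i-1}<m(t)\le2^{-i}\}\;,\qquad I=\{i:T_i\neq\emptyset\}\;.
\]
The same claim shows that $T_i\subset[c4^{-i},4^{-i}/\delta]$. Each $T_i$ therefore contributes at most $C\log(2/\delta)$, and it remains to bound $|I|$. We may assume that $I$ is non-empty. Its largest element $i_*$ satisfies $4^{-i_*}\ge\delta\eps$.

Let $j$ be the least integer with $2^j\ge2C_0\log(2/\delta)$, and put $r_i=2^{i+j}$. For each $i\in I$, Lemma~\ref{l:mass} provides a parameter $s_i$ with $2^{-i-3}<m(s_i)\le2^{-i}$ at which
\begin{equation}\label{e:response}
\sum_{z,z'\in\Lambda_{r_i}}D_0(z,z')\gtrsim\delta^5\,2^{-4j}\,r_i^4\gtrsim\delta^6r_i^4\;.
\end{equation}
We now work at the single parameter $s=s_{i_*}$. If $i\in I$ and $i\le i_*-3$, then $m(s_i)>m(s)$, so that $s_i>s$. Lemma~\ref{l:DtoH} and the monotonicity of $H$ give $\sum_{\Lambda_{4r_i}}H\gtrsim\delta^{12}r_i$ at $s$ for all these $i$.

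Let $R=r_{i_*}$ and let $A$ be the indicator function of $\Lambda_{5R}\times\Lambda_{5R}$. Then $\|A\|\lesssim R^4$, while \eqref{e:response} gives $D_w(A)\gtrsim\delta^6R^4$ for all $w\in\Lambda_{4R}$. Theorem~\ref{t:key} applies with $2^n=4R$, with $\alpha$ of order $\delta^6$ and with $\gamma$ of order $\delta^{12}$. Hence
\[
|I|\le3+C\delta^{-36}\sqrt{i_*+j+2}\lesssim\delta^{-36}\sqrt{\log(2/(\delta\eps))}\;.
\]
Multiplying by $\log(2/\delta)$ gives the result.
\end{proof}

\section{Correlation Inequalities and Random Walks}\label{s:ineq}

Until further notice, $\Lambda$ is finite. Given a potential $v\in\R^\Lambda$, we perturb the quartic model by replacing $t$ with $t+v_x$ at the site $x$. We perturb the XY model by giving the edge $\{x,y\}$ the coupling $\beta_{xy}=\beta e^{-v_x-v_y}$. In both cases a constant potential is a shift of $t$. We write $Z_v$, $\scal\cdot_v$ and $G_v$ for the partition function, expectation and two-point function, and set
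\[
D^v_w(z,z')=-\frac{\partial}{\partial v_w}G_v(z,z')\;.
\]
This is the covariance of $\ph_z\cdot\ph_{z'}$ with $|\ph_w|^2$ in the quartic model, and with $\sum_{y\sim w}\beta_{wy}\,\ph_w\cdot\ph_y$ in the XY model. In particular $D_w^0=D_w$.

\subsection{Convexity}

Ginibre's inequalities \cite{Gin} state that monomials in $\ph,\bar\ph$ have non-negative expectations, and that the real parts of any two monomials are positively correlated. Expectations of monomials therefore increase with $\Lambda$ and with the couplings, and decrease with $v$. The proof rests on the inequality
\begin{equation}\label{e:Ginibre}
\iint\prod_i\big(\cos(n_i\cdot\theta)\pm\cos(n_i\cdot\theta')\big)\,d\theta\,d\theta'\ge0\;,
\end{equation}
valid for all $n_i\in\Z^\Lambda$ and all choices of signs. It gives more than the positivity of $D$.

\begin{lemma}\label{l:convex}
For every kernel $A$ supported in $\Lambda\times\Lambda$, the function $v\mapsto Z_v^2D_w^v(A)$ is the Laplace transform of a positive measure on $\R^\Lambda$. In particular,
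\begin{equation}\label{e:convex}
D_w(A)^2\le D_w^v(A)\,D_w^{-v}(A)\,\Big(\frac{Z_vZ_{-v}}{Z_0^2}\Big)^2\;.
\end{equation}
\end{lemma}

\begin{proof}
For observables $F,F'$, the quantity $2Z_v^2\scal{F;F'}_v$ is the integral of
\[
\big(F(\ph)-F(\ph')\big)\big(F'(\ph)-F'(\ph')\big)
\]
against two copies of the unnormalised measure.

For the XY model, expand the exponentials and use \eqref{e:Ginibre}. This exhibits $Z_v^2D^v_w(A)$ as a power series in the $\beta_{xy}$ with non-negative coefficients. Each monomial is the exponential of an affine function of $v$, as required.

For the quartic model write $\ph_x=r_xe^{i\theta_x}$. Expand the exponential of the edge terms, and repeatedly use
\[
2(ab\pm a'b')=(a+a')(b\pm b')+(a-a')(b\mp b')\;.
\]
By \eqref{e:Ginibre}, integrating out the angles leaves a power series with non-negative coefficients in the variables $r_x+r'_x$ and $r_x-r'_x$. The single-site weights are symmetric under each exchange $r_x\leftrightarrow r'_x$, so terms containing an odd power of some $r_x-r'_x$ can be discarded. What remains is the integral of $\exp(-\sum_xv_x(r_x^2+r_x'^2))$ against a positive measure that does not depend on $v$.

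The bound \eqref{e:convex} is the Cauchy--Schwarz inequality for the measure just found.
\end{proof}

\subsection{The sum rule}

Both models, with or without a potential, have the form
\[
\exp\Big(\sum_{x,y}J_{xy}\bar\ph_x\ph_y\Big)\prod_x\rho_x(|\ph_x|^2)\,d^2\ph_x\;,\qquad J_{xy}=J_{yx}\ge0\;,
\]
where $\rho_x(s)=\delta(s-1)$ for the XY model. For $\ell\in[0,\infty)^\Lambda$, let $Z_{[\ell]}$ and $G_{[\ell]}$ refer to the model in which $\rho_x(s)$ is replaced by $\rho_x(s+\ell_x)$. In the quartic model this adds the potential $g\ell$. In the XY model it reduces the length of $\ph_x$ to $\sqrt{1-\ell_x}\le e^{-\ell_x/2}$, and $Z_{[\ell]}$ vanishes unless $\ell<1$. Ginibre's inequalities thus give, in both cases,
\begin{equation}\label{e:dominate}
G_{[\ell]}\le G_v\le G\qquad\text{whenever }0\le v\le g\ell\;.
\end{equation}

Consider paths $x=x_0,\dots,x_p=y$, with $p\ge0$, carrying holding times $t_0,\dots,t_p>0$. Let $\ell_u=\sum_it_i\mathbf 1\{x_i=u\}$ be the local time. Define a measure $P_{xy}$ on such paths by the weight
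\[
\frac{Z_{[\ell]}}Z\prod_{i=1}^pJ_{x_{i-1}x_i}\prod_{i=0}^pdt_i\;.
\]
The random walk representation of Brydges, Fr\"ohlich and Spencer \cite{BFS}, see also \cite{FFS}, states that $P_{xy}$ has total mass $G(x,y)$ and that
\begin{equation}\label{e:BFS}
\scal{\ph_x\bar\ph_y\,\ph_z\bar\ph_{z'}}=\int G_{[\ell]}(z,z')\,dP_{xy}+\int G_{[\ell]}(z,y)\,dP_{xz'}\;.
\end{equation}
The first integral is at most $G(x,y)G(z,z')$. The second is one of the two terms in the expansion of $\scal{\ph_x\bar\ph_{z'}\,\ph_y\bar\ph_z}$. Consequently
\begin{equation}\label{e:Lebowitz}
0\le\scal{\ph_x\cdot\ph_y\,;\ph_z\cdot\ph_{z'}}\le\scal{\ph_x\ph_y\bar\ph_z\bar\ph_{z'}}\le G(x,z)G(y,z')+G(x,z')G(y,z)\;.
\end{equation}
This also holds in the presence of any potential.

Next, cut a path at one or two marked times and integrate over the pieces in turn. Together with \eqref{e:BFS} and \eqref{e:dominate}, this gives
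\begin{equation}\label{e:moments}
\begin{gathered}
\int\ell_x\,dP_{00}=\int G_{[\ell]}(x,0)\,dP_{0x}=H(x)\;,\\
\int\ell_x\ell_y\,dP_{00}\le2\,G(0,x)G(x,y)G(y,0)\;.
\end{gathered}
\end{equation}

\begin{lemma}\label{l:sumrule}
For all $z,z'\in\Lambda$,
\[
\int\big(G(z,z')-G_{[\ell]}(z,z')\big)\,dP_{00}\le G(z,0)\,G(0,z')\;.
\]
\end{lemma}

\begin{proof}
By \eqref{e:BFS} with $x=y=0$, the left-hand side equals
\[
\int G_{[\ell]}(z,0)\,dP_{0z'}-\scal{\ph_z\cdot\ph_{z'}\,;|\ph_0|^2}\;.
\]
The covariance is non-negative, and the integral is bounded using \eqref{e:dominate}.
\end{proof}

\subsection{Infinite volume}

We recall the classical consequences of reflection positivity; see \cite{Sok,FFS} for accounts. For $t>0$ correlations decay exponentially by the Lieb--Simon inequality \cite{BFS}, and free and periodic boundary conditions give the same two-point function. The infrared bound $\hat G(p)\lesssim|p|^{-2}$ of \cite{FSS} therefore holds, and it gives $\sum_{x\in\Lambda_r}G(0,x)\lesssim r^2$. The Messager--Miracle-Sol\'e inequalities \cite{MMS,MMP} give $G(0,x)\le G(0,y)$ when $|x|\ge3|y|$. Hence
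\begin{equation}\label{e:IR}
G(x,y)\le C_1\Gamma(x-y)\;.
\end{equation}
By monotonicity, \eqref{e:IR} holds in every finite volume. It then extends to $t=0$ by continuity in finite volume. By \eqref{e:Lebowitz}, all two- and four-point functions increase to finite, translation invariant limits as $\Lambda\uparrow\Z^3$.

For $t>0$ there is moreover a positive measure $\sigma_t$ on $[m(t),\infty]$ such that
\begin{equation}\label{e:spectral}
\bar G_t(n):=\sum_{x\,:\,x_1=n}G(0,x)=\int e^{-\mu|n|}\,\sigma_t(d\mu)\;,\qquad\int(\mu\wedge1)\,\sigma_t(d\mu)\lesssim1\;.
\end{equation}
The last inequality is the infrared bound for $\hat G(\pi,0,0)=\int\tanh(\mu/2)\,\sigma_t(d\mu)$.

\begin{proof}[Proof of Lemma~\ref{l:DtoH}]
In the XY model, let $w\sim y$ and let $O$ be a monomial. Ginibre's inequality, applied to $\operatorname{Re}(\ph_w\ph_yO)$ and $\ph_w\cdot\ph_y$, gives
\[
2\,G(w,y)\,\scal{\ph_w\ph_yO}\le\scal{\ph_w^2O}+\scal{\ph_y^2O}\;.
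\]
Here $G(w,y)\gtrsim1$, by comparison with a single edge. Combining this with \eqref{e:Lebowitz}, we obtain
\[
D_w(z,z')\lesssim\sum_{|y-w|\le1}\scal{\ph_y^2\bar\ph_z\bar\ph_{z'}}\;,\qquad\scal{E_0;E_x}\lesssim\sum_{|y-x|\le2}H(y)\;.
\]
For the quartic model these bounds are immediate from \eqref{e:Lebowitz}. The second one gives the claim about $S_r$.

For the other claim let $X=\sum_{z\in\Lambda_{2r}}\ph_z$ and $Y=\sum_{y\in\Lambda_{r+1}}\ph_y^2$. Summing the translates of the hypothesis over $w\in\Lambda_r$ yields
\[
\zeta r^7\lesssim\scal{Y\bar X^2}\le\scal{|Y|^2}^{1/2}\scal{|X|^4}^{1/2}\;.
\]
By \eqref{e:Lebowitz} and \eqref{e:IR} we have $\scal{|X|^4}\le2\scal{|X|^2}^2\lesssim r^{10}$. Since $\scal{|Y|^2}\lesssim r^3\sum_{\Lambda_{4r}}H$, the claim follows.
\end{proof}

\section{Bounds for Weak Defects}\label{s:defect}

Throughout this section $t\in[0,1]$. We first show that the response survives a repulsive potential that is small in two senses. No regularity is required of the potential, which matters because it will be supported on a random path.

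\begin{lemma}\label{l:defect}
There is $c_0\in(0,1]$ with the following property. Let $\Lambda$ be finite, and suppose that $v\ge0$ satisfies
\begin{equation}\label{e:weak}
\sup_x\sum_yv_y\,\Gamma(x-y)\le c_0\;,\qquad\sum_{x,y}v_xv_y\,\Gamma(x-y)^2\le1\;.
\end{equation}
Then, for every kernel $A$ supported in $\Lambda\times\Lambda$,
\[
G(A)-G_v(A)\gtrsim\frac1{\|A\|}\sum_wv_w\,D_w(A)^2\;.
\]
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{e:stable}
G_{sv}(z,z')\le2C_1\Gamma(z-z')\qquad\text{for all }|s|\le1\;.
\end{equation}
For $s\ge0$ this follows from \eqref{e:IR} and monotonicity. Note that \eqref{e:weak} implies $v\le1$. For any $s\in[-1,1]$ at which the bound in \eqref{e:stable} holds, \eqref{e:Lebowitz} therefore gives
\begin{equation}\label{e:Dupper}
D_w^{sv}(z,z')\lesssim\Gamma(z-w)\,\Gamma(z'-w)\le\Gamma(z-z')\big(\Gamma(z-w)+\Gamma(z'-w)\big)\;.
\end{equation}
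The last step is the triangle inequality. At such $s$ we thus have
\[
|\partial_sG_{sv}(z,z')|\le Cc_0\,\Gamma(z-z')\;.
\]
If $Cc_0<C_1$, then \eqref{e:stable} follows by continuity in $s$, since $\Lambda$ is finite.

Next we bound $\partial_s^2\log Z_{sv}$. In the quartic model it is the variance of $\sum_xv_x|\ph_x|^2$. In the XY model it is the variance of $\sum_{\{x,y\}}(v_x+v_y)\beta_{xy}\,\ph_x\cdot\ph_y$, plus a term bounded by $C\sum_xv_x^2$. In both cases \eqref{e:Lebowitz}, \eqref{e:stable} and \eqref{e:weak} give
\[
\partial_s^2\log Z_{sv}\lesssim\sum_{x,y}v_xv_y\,\Gamma(x-y)^2\le1\;.
\]
Hence $Z_{sv}Z_{-sv}\lesssim Z_0^2$ for $s\in[0,1]$. We also have $D_w^{-sv}(A)\lesssim\|A\|$ by \eqref{e:Dupper}. The convexity bound \eqref{e:convex} now yields
\[
D_w^{sv}(A)\gtrsim D_w(A)^2/\|A\|\;.
\]
It remains to insert this into $G(A)-G_v(A)=\int_0^1\sum_wv_wD_w^{sv}(A)\,ds$.
\end{proof}

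We now extract from the local time of a loop a potential that satisfies \eqref{e:weak} and has large total mass.

\begin{lemma}\label{l:extract}
Let $\Lambda\supset\Lambda_{2^n}$ be finite, with $n\ge1$, and let $\gamma\in(0,1]$. Let $I\subset\{0,\dots,n\}$ be such that $\sum_{\Lambda_{2^k}}H\ge\gamma2^k$ for all $k\in I$. Then there is a measurable map $\ell\mapsto v(\ell)$ such that $v(\ell)$ is supported in $\Lambda_{2^n}$, satisfies \eqref{e:weak} and $0\le v(\ell)\le g\ell$, and
\[
\int\sum_wv_w(\ell)\,dP_{00}\gtrsim\frac{\gamma^2|I|}{\sqrt n}\;.
\]
\end{lemma}

\begin{proof}
We may assume that $I$ is non-empty. Let $K=C_2/\gamma$, with $C_2\ge1$ to be chosen. Fix $k\in I$ and write $r=2^k$. Let $B_k$ be the set of $x\in\Lambda_r$ such that
\[
\sum_{y\in\Lambda_r}\ell_y\le Kr^2\qquad\text{and}\qquad\sum_{y\in\Lambda_r}\ell_y\,\Gamma(x-y)^2\le Kn\;.
\]
The first condition does not involve $x$, and $B_k$ is empty when it fails. Put $L_k=\sum_{x\in B_k}\ell_x$, so that $L_k\le K4^k$.

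By \eqref{e:moments}, \eqref{e:IR} and the bound $2\Gamma(x)\Gamma(y)\le\Gamma(x)^2+\Gamma(y)^2$,
\begin{align*}
\int\sum_{x,y\in\Lambda_r}\ell_x\ell_y\,dP_{00}&\lesssim\sum_{x,y\in\Lambda_r}\Gamma(x)^2\,\Gamma(x-y)\lesssim r^3\;,\\
\int\sum_{x,y\in\Lambda_r}\ell_x\ell_y\,\Gamma(x-y)^2\,dP_{00}&\lesssim\sum_{x,y\in\Lambda_r}\Gamma(x)^2\,\Gamma(x-y)^3\lesssim rn\;.
\end{align*}
Markov's inequality then gives $\int\sum_{x\in\Lambda_r\setminus B_k}\ell_x\,dP_{00}\lesssim r/K$. On the other hand, $\int\sum_{x\in\Lambda_r}\ell_x\,dP_{00}\ge\gamma r$ by \eqref{e:moments}. For $C_2$ large enough we conclude that
\begin{equation}\label{e:Lk}
\int L_k\,dP_{00}\ge\tfrac12\gamma\,2^k\;.
\end{equation}

If $L_k=0$, set $v^k=0$. Otherwise define
\[
v^k_x=\vartheta_k\,\ell_x\mathbf 1\{x\in B_k\}\;,\qquad\vartheta_k=\min\Big\{g,\ \frac{c_0}{2\sqrt{KnL_k}}\Big\}\;.
\]
Clearly $v^k\le g\ell$. The second condition in \eqref{e:weak} holds because the sum appearing there is at most $\vartheta_k^2L_kKn\le1$. For the first, fix $x$ and let $x'$ be a point of $B_k$ closest to $x$. Then $\Gamma(x-y)\le2\Gamma(x'-y)$ for all $y\in B_k$. By the Cauchy--Schwarz inequality,
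\[
\sum_yv_y^k\,\Gamma(x-y)\le2\vartheta_k\,L_k^{1/2}\Big(\sum_{y\in B_k}\ell_y\,\Gamma(x'-y)^2\Big)^{1/2}\le2\vartheta_k\sqrt{KnL_k}\le c_0\;.
\]

Among the potentials $v^k$ with $k\in I$, let $v(\ell)$ be the first one of largest total mass, and call this mass $M$. Since $\vartheta_kL_k\le M$ whenever $L_k>0$, we have
\[
L_k\le M/g+\min\{CKnM^2,\ K4^k\}\qquad\text{for all }k\in I\;.
\]
Dividing by $2^k$ and summing the resulting geometric series gives
\[
\sum_{k\in I}2^{-k}L_k\lesssim M+K\sqrt n\,M\lesssim\gamma^{-1}\sqrt n\,M\;.
\]
We integrate this with respect to $P_{00}$ and use \eqref{e:Lk}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:key}]
Let $I$ be the set being counted. The hypothesis and the definition of $I$ involve finitely many correlation functions. After halving $\alpha$ and $\gamma$, we may therefore assume that the corresponding inequalities hold in a large finite volume $\Lambda$. Let $v(\ell)$ be given by Lemma~\ref{l:extract}. By \eqref{e:dominate} and Lemma~\ref{l:defect}, for $P_{00}$-almost every loop,
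\[
G(A)-G_{[\ell]}(A)\ge G(A)-G_{v(\ell)}(A)\gtrsim\alpha^2\|A\|\sum_wv_w(\ell)\;.
\]
By Lemma~\ref{l:sumrule} and \eqref{e:IR}, the integral of the left-hand side is at most $C_1^2\|A\|$. By Lemma~\ref{l:extract}, the integral of the right-hand side is at least $c\,\alpha^2\gamma^2\|A\|\,|I|/\sqrt n$.
\end{proof}

\section{From the Mass Gap to the Response}\label{s:mass}

It remains to prove Lemma~\ref{l:mass}. The difficulty is that the gap might close through states of very small spectral weight, without much change in $\chi$. We exclude this by a version of the argument of Glimm and Jaffe \cite{GJ}, which shows that such states move slowly as $t$ varies. For $\kappa\in[0,1]$ let
\[
\chi_\kappa(t)=\sum_xG(0,x)\,e^{\kappa x_1}\;.
\]

\begin{lemma}\label{l:step}
There is $c_1>0$ such that the following holds. Let $t\in(0,1]$, $\kappa\in[0,1]$ and $\chi_\kappa(t)\le N$, with $N\ge1$. Then every $t'\in[t-c_1/N,t]$ satisfies $t'>0$ and $m(t')\ge\kappa$.
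\end{lemma}

\begin{proof}
In finite volume let $f(s)=\max_x\sum_yG(x,y)e^{\kappa(y_1-x_1)}$, computed at parameter $s$. By \eqref{e:Lebowitz}, $|f'|\le Cf^2$ almost everywhere on $[-1,1]$, uniformly in $\Lambda$. Since $f(t)\le N$, we get $f\le2N$ on $[t-2c_1/N,t]$ if $c_1$ is small enough. Letting $\Lambda\uparrow\Z^3$ shows that $\chi\le\chi_\kappa\le2N$ on this interval. The interval is therefore contained in $[0,1]$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:mass}]
By \eqref{e:spectral}, for $0\le\kappa<m(t)$,
\begin{equation}\label{e:chikappa}
\chi_\kappa(t)\lesssim\int\frac{\sigma_t(d\mu)}{(\mu-\kappa)\wedge1}\;.
\end{equation}
In particular $\chi(t)\lesssim(m(t)\wedge1)^{-2}$. Lemma~\ref{l:step} with $\kappa=0$ then gives the first claim.

Now let $m_0=m(t)\le1$ and $m_0^2\ge\delta t$. We claim that, for $\eta=c_2\delta$ with $c_2\le\frac14$ small enough, there is $t'\in(0,t)$ such that
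\begin{equation}\label{e:pole}
m(t')\in[\tfrac14m_0,\tfrac12m_0]\;,\qquad\sigma_{t'}\big([0,\tfrac34m_0]\big)\ge\eta/m_0\;.
\end{equation}
Suppose not. We decrease the parameter from $t$ in steps of length $cm_0^2$, where $c$ is small and independent of $\eta$.

As long as $m(s)\ge m_0/2$, we take $\kappa=\frac78m(s)$. Then \eqref{e:chikappa} and \eqref{e:spectral} give $\chi_\kappa(s)\lesssim m_0^{-2}$. By Lemma~\ref{l:step}, each step keeps the parameter positive and multiplies $m$ by at least $\frac78$. After finitely many steps we therefore reach a parameter at which $m\in[\frac7{16}m_0,\frac12m_0]$.

From then on, and as long as $m(s)\ge m_0/4$, we take $\kappa=m(s)-\eta m_0$. Since \eqref{e:pole} fails at $s$, the region $\mu\le\frac34m_0$ contributes at most $m_0^{-2}$ to the integral in \eqref{e:chikappa}. In the complementary region $\mu-\kappa\ge\mu/3$, so its contribution is at most $Cm_0^{-2}$. Each step thus keeps the parameter positive and lowers $m$ by at most $\eta m_0$. At least $3/(16\eta)$ such steps can be made, which forces $t\gtrsim m_0^2/\eta$. For small $c_2$ this contradicts $m_0^2\ge\delta t$, and \eqref{e:pole} follows.

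By \eqref{e:pole} and \eqref{e:spectral}, for $n\ge0$,
\[
\bar G_{t'}(n)\ge\frac\eta{m_0}e^{-3m_0n/4}\;,\qquad\bar G_t(n)\le\frac C{m_0}e^{-m_0n}\;,
\]
where we may take $C\ge1$. The second bound is at most half of the first once $e^{m_0n/4}\ge2C/\eta$. We sum over these $n$ and use $\bar G_{t'}\ge\bar G_t$ for all other $n$. This gives
\[
\chi(t')-\chi(t)\gtrsim\delta^4m_0^{-2}\;.
\]

For parameters $s\in[t',t]$ we have $m(s)\ge m_0/4$. By \eqref{e:Lebowitz} and \eqref{e:spectral}, uniformly in such $s$,
\begin{equation}\label{e:tail}
\sum_{(z,z')\notin\Lambda_r\times\Lambda_r}D_0(z,z')\lesssim\chi(s)\sum_{n\ge r-1}\bar G_s(n)\lesssim m_0^{-4}e^{-m_0r/4}\;.
\end{equation}
In finite volume $-\partial_sG=\sum_wD_w$, and \eqref{e:Lebowitz} bounds $D_w$ by a summable product of infinite-volume two-point functions at $t'$. Dominated convergence and translation invariance therefore give
\[
\chi(t')-\chi(t)=\int_{t'}^t\sum_{z,z'}D_0(z,z')\,ds\;.
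\]
Since $t\le m_0^2/\delta$, there is $s\in[t',t]$ at which $\sum_{z,z'}D_0(z,z')\gtrsim\delta^5m_0^{-4}$. By \eqref{e:tail}, at least half of this sum comes from $\Lambda_r\times\Lambda_r$ as soon as $r\ge C_0m_0^{-1}\log(2/\delta)$, provided that $C_0$ is large enough.
\end{proof}

\begin{thebibliography}{MMP78}

\bibitem[ADC21]{ADC} M.~Aizenman and H.~Duminil-Copin. Marginal triviality of the scaling limits of critical 4D Ising and $\phi^4_4$ models. \emph{Ann. of Math.} 194 (2021), 163--235.

\bibitem[AF86]{AF} M.~Aizenman and R.~Fern\'andez. On the critical behavior of the magnetization in high-dimensional Ising models. \emph{J. Stat. Phys.} 44 (1986), 393--454.

\bibitem[AG83]{AG} M.~Aizenman and R.~Graham. On the renormalized coupling constant and the susceptibility in $\phi^4_4$ field theory and the Ising model in four dimensions. \emph{Nuclear Phys. B} 225 (1983), 261--288.

\bibitem[Aiz82]{Aiz} M.~Aizenman. Geometric analysis of $\phi^4$ fields and Ising models. \emph{Comm. Math. Phys.} 86 (1982), 1--48.

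\bibitem[BFS82]{BFS} D.~Brydges, J.~Fr\"ohlich and T.~Spencer. The random walk representation of classical spin systems and correlation inequalities. \emph{Comm. Math. Phys.} 83 (1982), 123--150.

\bibitem[FFS92]{FFS} R.~Fern\'andez, J.~Fr\"ohlich and A.~D. Sokal. \emph{Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory}. Springer, 1992.

\bibitem[Fr\"o82]{Fro} J.~Fr\"ohlich. On the triviality of $\lambda\phi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions. \emph{Nuclear Phys. B} 200 (1982), 281--296.

\bibitem[FSS76]{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976), 79--95.

\bibitem[Gin70]{Gin} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16 (1970), 310--328.

\bibitem[GJ74]{GJ} J.~Glimm and A.~Jaffe. $\phi^4_2$ quantum field model in the single-phase region: differentiability of the mass and bounds on critical exponents. \emph{Phys. Rev. D} 10 (1974), 536--539.

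\bibitem[Has19]{Has} M.~Hasenbusch. Monte Carlo study of an improved clock model in three dimensions. \emph{Phys. Rev. B} 100 (2019), 224517.

\bibitem[HS22]{HS} M.~Hairer and R.~Steele. The $\Phi^4_3$ measure has sub-Gaussian tails. \emph{J. Stat. Phys.} 186 (2022), 38.

\bibitem[Hua26]{Hua} Huang. A one-bubble inequality and non-Gaussian limits of the critical three-dimensional Ising model. Preprint, as cited in \cite{LMX}.

\bibitem[LMX26]{LMX} X.~Li, W.~Mei and A.~Xia. Scaling relations for the three-dimensional Ising model. arXiv:2612.27027, 2026.

\bibitem[MMP78]{MMP} A.~Messager, S.~Miracle-Sol\'e and C.~Pfister. Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. \emph{Comm. Math. Phys.} 58 (1978), 19--29.

\bibitem[MMS77]{MMS} A.~Messager and S.~Miracle-Sol\'e. Correlation functions and boundary conditions in the Ising ferromagnet. \emph{J. Stat. Phys.} 17 (1977), 245--262.

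\bibitem[Qiu26]{Qiu} Z.~Qiu. Universal rotational invariance of three-dimensional spin models. arXiv:2612.26587, 2026.

\bibitem[Sok82]{Sok} A.~D. Sokal. An alternate constructive approach to the $\varphi^4_3$ quantum field theory, and a possible destructive approach to $\varphi^4_4$. \emph{Ann. Inst. H. Poincar\'e A} 37 (1982), 317--398.

\end{thebibliography}

\end{document}
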